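\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
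\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mgb}{\overline{\mathcal M}_{g,n}}
\newcommand{\un}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\HH}{\mathbf H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\aj}{aj}

\title{On Harer stability for the moduli stack of curves in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Harer's vanishing and stability theorems for the coherent cohomology of the tautological vector bundles on the moduli stack of stable pointed curves, over any $\bbZ_{(p)}$-algebra and for every prime $p$. In particular, in each degree, the logarithmic Hodge, de Rham and crystalline cohomology of the moduli stack of curves with a tangent vector is independent of the genus for large genus, torsion included.
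\end{abstract}

\maketitle

\section{Introduction.}

Let $\Mgb$ be the stack over $\bbZ$ of stable curves of genus $g$ with markings $x_1,\dots,x_n$, let $\partial$ be its boundary divisor, and write $\Mgb^R$ for its base change to a ring $R$. Fringuelli--Viviani \cite{FV} proved that $H^1(\Mgb^R,\cO)=0$ over every field, and that the Picard group is the same over all fields of characteristic $p\neq 2$. The difficulty lies in the $p$-primary part, which the topology of the complex moduli space does not control directly.

In higher degree, the structure of the complex moduli space rests on two theorems of Harer. In a fixed degree and for large genus, the compactly supported cohomology vanishes \cite{Har86} and the cohomology does not depend on the genus \cite{Har85}. These theorems pass to $\ell$-adic cohomology in characteristic $p\neq\ell$. They do not pass formally to Hodge, de Rham or integral crystalline cohomology, because the cohomology of a special fiber can be larger than the mod $p$ cohomology of the generic fiber (see \cite[\S 2]{BMS}). In this paper we prove both theorems for these theories, in every degree and at every prime. They will follow from statements about a larger class of vector bundles.

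To state the results, let $n\geq 1$, let $\pi$ be the universal curve and put $\omega_{\log}=\omega_\pi(\sum x_j)$. Denote by $L_j$ the cotangent line at $x_j$, and set
$$L^a=\bigotimes_j L_j^{a_j}\quad (a\in\bbZ^n),\qquad \cE_r=\pi_*\omega_{\log}^{r}\quad (r\geq 1),\qquad \Omega^j=\Omega^j_{\Mgb}(\log\partial).$$
A \emph{tautological bundle} is a bundle $\cV=\Phi(\cE_1,\dots,\cE_r)\otimes L^a$, where $a$ and the strict polynomial functor $\Phi$ do not depend on $g$. For instance, $\Phi$ can be any tensor product of exterior, symmetric and divided powers.

\begin{ThmA}
Fix a prime $p$, integers $n\geq 1$ and $i\geq 0$, and a tautological bundle $\cV$. There is an integer $g_0$ such that, for all $g\geq g_0$ and all $\bbZ_{(p)}$-algebras $R$:
\begin{enumerate}
\item $H^q(\Mgb^R,\cV(-\partial))=0$ for $q\leq i$.
\item $H^q(\Mgb^R,\Omega^j(-\partial))=0$ for $q,j\leq i$. Hence the compactly supported de Rham cohomology $H^q(\Mgb^R,\Omega^\bullet(-\partial))$ vanishes for $q\leq i$.
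\end{enumerate}
\end{ThmA}

Now fix a smooth $2$-pointed curve of genus one over $\bbZ_{(p)}$. Gluing it at $x_1$ defines the \emph{stabilization morphism}
$$s:\Mgb\to\Mb_{g+1,n}.$$
Restriction of differentials gives maps $s^*\cE_r\to\cE_r$, and hence maps $s^*\cV\to\cV$ when $a_1=0$. Let $\cM^1_{g,n}$ be the stack of smooth pointed curves with a non-zero tangent vector at $x_1$. It has the normal crossing compactification $\mathbb P(\cO\oplus L_1)\to\Mgb$, and by its Hodge and de Rham cohomology we mean the logarithmic cohomology of this compactification. The morphism $s$ induces maps on these groups (see Section \ref{S:main}). Over $\bbC$ they are Harer's maps for surfaces with one boundary component.

\begin{ThmB}
Fix $p,n,i$ and $\cV$ as above, with $a_1=0$ and all $a_j\geq 0$. There is an integer $g_0$ such that, for all $g\geq g_0$, all $\bbZ_{(p)}$-algebras $R$ and all $q\leq i$:
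\begin{enumerate}
\item $s^*:H^q(\Mb_{g+1,n}^R,\cV)\to H^q(\Mgb^R,\cV)$ is an isomorphism.
\item The stabilization maps
$$H^q_{\mathrm{Hodge}}(\cM^1_{g+1,n}/R)\to H^q_{\mathrm{Hodge}}(\cM^1_{g,n}/R),\qquad H^q_{\mathrm{dR}}(\cM^1_{g+1,n}/R)\to H^q_{\mathrm{dR}}(\cM^1_{g,n}/R)$$
are isomorphisms.
\end{enumerate}
\end{ThmB}

When $R$ is the ring of Witt vectors of a perfect field, Theorem B(2) is the stability of integral logarithmic crystalline cohomology. We also deduce that $H^q(\Mgb^R,\cO)$ is independent of $g$ and of $n\geq 0$ in large genus (Corollary \ref{C:O}). Our $g_0$ depends on $p$ and is not effective, and we do not compute the stable groups.

The closest earlier results that we know of are the following.
\begin{itemize}
\item In characteristic zero, Theorems A(2) and B(2) follow, with linear ranges, from \cite{Har85,Har86} and mixed Hodge theory. The stable groups are then given by Madsen--Weiss \cite{MW}.
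\item Integral $p$-adic Hodge theory \cite{FM,DI} compares a special fiber with the generic fiber in degrees that are small with respect to $p$.
\item For all $g$, the Picard group and $H^1(\cO)$ are treated in \cite{FV}, and the Brauer group over $\bbZ$ is studied by Bartling--Ito \cite{BI}.
\item Arbarello--Cornalba \cite{AC98} derive the low degree rational cohomology of $\Mgb^{\bbC}$ from Harer's vanishing theorem. They discuss the problem of proving that theorem algebraically in \cite{AC08}.
\end{itemize}
We use neither Harer's theorems nor Teichm\"uller theory.

\vspace{0.1cm}

We now describe the proof. The essential case of Theorem A is that of $L^a(-\partial)$ over $\Fp$. Kodaira vanishing is not available, and these line bundles are not negative anyway, since $L_j$ is nef and big. For $m\in\bbR^n$ with $\sum m_j=0$ we introduce a monomial ideal $\cJ(m)$ supported on the boundary, the \emph{flow ideal}. The sheaf $\bigotimes L_j^{m_j^2}\otimes\cJ(m)$ approximates the pull-back of a theta bundle along an Abel--Jacobi section, so it is positive in at most $g$ of the $3g-3+n$ directions. The argument is an induction on the cohomological degree, with two parts.
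\begin{itemize}
\item A class with coefficients in a flow ideal is killed by a high power of Frobenius. The Cartier isomorphism removes the Frobenius twists one at a time, as in \cite{DI,Hara}. Each step enlarges the ideal slightly. The number of steps depends on $g$, but the losses form a convergent series.
\item Every class comes from a flow ideal, up to contributions of boundary strata. A stratum with two large components contributes nothing, by the K\"unneth formula. On a suitably chosen stratum with one large component, the class again has coefficients in a flow ideal.
\end{itemize}
Theorem B is deduced from Theorem A. We use a coherent version of the complex of non-separating curve systems of \cite{Har85}, together with the argument for the contractibility of the Ran space \cite[3.4.1]{BD}.

\vspace{0.1cm}

Section \ref{S:prel} collects facts on tautological bundles and dual graphs. Section \ref{S:mon} introduces monomial ideals and flow ideals. Section \ref{S:van} contains the induction just described. Section \ref{S:stab} proves stability for the line bundles $L^a$. Theorems A and B are proved in Section \ref{S:main}, and Section \ref{S:cons} gives two consequences. The Appendix proves the vanishing theorem for theta bundles which is used in Section \ref{S:mon}.

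\begin{convention}
In Sections \ref{S:prel}--\ref{S:stab} the base field is $\Fp$, extended to $\Fpb$ when convenient. A \emph{product} is a finite product $Y$ of stacks $\Mb_{g_v,n_v}$ with all $n_v\geq 1$. Its boundary is again denoted by $\partial$. The letter $\cN$ always denotes a nef line bundle on $Y$ which is an external product of elements of the tautological Picard groups of \cite{FV}. This class of line bundles is stable under pull-back by gluing and forgetful maps.
\end{convention}

\section{Preliminaries}\label{S:prel}

\subsection{The cotangent line bundles}

We identify the universal curve with $\pi:\Mb_{g,n+1}\to\Mgb$ and write $D_j$ for its sections. Then $L_{n+1}=\omega_{\log}$ and $L_j=\pi^*L_j(D_j)$.

\begin{fact}\label{F:keel}\cite[Thm. 0.4]{Keel}
In positive characteristic $L_j$ is semi-ample, and it has positive degree on every complete curve that meets the interior $\cM_{g,n}$.
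\end{fact}

\begin{fact}\label{F:agg}\cite{Agg}
For fixed $n$ and $g\to\infty$, uniformly in $d_1+\dots+d_n=3g-3+n$,
$$\int_{\Mgb}\prod_j\psi_j^{d_j}\sim\frac{(6g-5+2n)!!}{24^g\,g!\,\prod_j(2d_j+1)!!}.$$
\end{fact}

These numbers do not depend on the characteristic, since $\Mgb$ is smooth and proper over $\bbZ$.

\begin{lem}\label{L:H0}
\noindent
\begin{enumerate}[(i)]
\item If $(g,n)\neq(0,3)$, then $H^0(\Mgb,\cN^{-1}(-\partial))=0$.
\item Given $n$ and $K$, for $g\gg0$ we have $H^0(\Mgb,L^a\otimes\cN^{-1}(-\partial))=0$ for all $\cN$ and all $a$ with $a_j\leq K$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) holds because $\partial\neq\emptyset$. For (ii), let $\gamma=\prod\psi_j^{d_j}$, where $\sum d_j=3g-4+n$ and all $d_j$ tend to infinity with $g$. The class $\gamma$ has non-negative degree on nef and on effective divisors. So a non-zero section gives $K\sum\psi_j\cdot\gamma\geq\delta_{\mathrm{irr}}\cdot\gamma$. On the other hand, Fact \ref{F:agg} for $\Mgb$ and $\Mb_{g-1,n+2}$ gives
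$$\frac{\psi_j\cdot\gamma}{\delta_{\mathrm{irr}}\cdot\gamma}\sim\frac{6g-5+2n}{12g(2d_j+3)}\longrightarrow 0.\qedhere$$
\end{proof}

\subsection{The tautological bundles}

Write $\cB^{(1)}$ for the Frobenius pull-back of a bundle $\cB$. Since $R^1\pi_*\omega_{\log}^r=0$ for $r\geq1$, there are exact sequences
\begin{gather}
0\to\Omega^1\to\cE_2\xrightarrow{\mathrm{res}}\cO^{n}\to0,\label{E:res}\\
0\to\cE_r^{(1)}\to\cE_{pr}\to\cE_{pr+1}\to\cE_{r+1}^{(1)}\to0,\label{E:twist}\\
0\to\pi^*\cE_r\to\cE_r\to\cQ\to0.\label{E:jets}
\end{gather}
The second comes from the logarithmic Cartier isomorphism of the universal curve \cite[Thm. 4.12]{Kato}. The third lives on $\Mb_{g,n+1}$, and $\cQ$ is the bundle of jets at $x_{n+1}$, filtered by the $L_{n+1}^u$ with $0\leq u<r$.

Call a bundle \emph{basic} if it is some $\cE_r$, or the kernel of the residue map of $\cE_2$ at some of the markings.

\begin{lem}\label{L:dev}
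Let $(h^q)_{q\geq0}$ be a cohomological functor on vector bundles. Suppose that $h^q$ vanishes for $q\leq i$ on all products $\cE_{r_1}\otimes\dots\otimes\cE_{r_d}$ with $d\geq0$. Then it vanishes for $q\leq i$ on every strict polynomial functor of basic bundles.
\end{lem}
\begin{proof}
By induction we may assume the conclusion for $q<i$. Then $h^i$ is injective on the first map of any right resolution by such bundles. A strict polynomial functor has a finite composition series. A simple one embeds in a tensor product of iterated Frobenius twists of its arguments. This follows from Steinberg's tensor product theorem \cite[II.3.17]{Jan}, because the simple functors with restricted highest weight embed in tensor powers \cite[\S 6.4]{Gre}. We conclude by applying the Frobenius twists of \eqref{E:res} and \eqref{E:twist} to one factor at a time.
\end{proof}

The proof uses finitely many exact sequences, whose shape does not depend on $g$. We will apply it to all $g$ at once, with $h^q$ taking values in a quotient of the category of sequences of vector spaces, or of systems of them.

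\subsection{Dual graphs}

Let $\Gamma$ be a connected stable graph with first Betti number $b_1(\Gamma)$. A vertex is a \emph{tripod} if $(g_v,n_v)=(0,3)$.

\begin{lem}\label{L:graph}
Suppose that $\Gamma$ has $n\geq1$ legs, that $b_1(\Gamma)\leq c$, and that at most $c$ vertices are not tripods. Then the number of edges is bounded in terms of $n$ and $c$.
\end{lem}
\begin{proof}
We have $\sum_v(n_v-2)=2b_1(\Gamma)-2+n$, so there are at most $3c+n$ tripods.
\end{proof}

A set of edges is \emph{non-separating} if $\Gamma$ stays connected when it is removed. Let $\Sigma_\Gamma$ be the simplicial complex of non-separating sets. Let $\Sigma'_\Gamma$ be the semi-simplicial set of sequences of distinct edges, each with an orientation, which form a non-separating set.

\begin{fact}\label{F:matroid}
The augmented cochain complexes of $\Sigma_\Gamma$ and $\Sigma'_\Gamma$, graded by the number of edges, have cohomology only in degree $b_1(\Gamma)$.
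\end{fact}

Indeed, $\Sigma_\Gamma$ is the complex of independent sets of a matroid of rank $b_1(\Gamma)$. This remains true when each edge is replaced by its two orientations, regarded as parallel elements. Such complexes are Cohen--Macaulay \cite{Bj}, and so are their complexes of injective words \cite{JW}.

\section{Monomial ideals and flows}\label{S:mon}

In this section we introduce the sheaves on which the induction runs.

\subsection{Monomial ideals}

A point of a product $Y$ has a dual graph $\Gamma$, with one connected component for each factor. \'Etale locally at that point, $\partial$ has equation $\prod_{e\in E(\Gamma)}t_e=0$, and the $t_e$ define a smooth map to an affine space. Our sheaves will locally be pulled back from multigraded modules on this space, so that exactness can be checked one multidegree at a time.

Let $\xi_\Gamma:Y_\Gamma\to Y$ be the gluing map from the product indexed by the vertices of $\Gamma$. It is finite and unramified. Its branches at a point with graph $\Gamma'$ are the contractions $\Gamma'\to\Gamma$. Its conormal bundle is $\bigoplus_e L_{e'}\otimes L_{e''}$, where $e',e''$ are the two halves of $e$. For $k\in\bbZ^{E(\Gamma)}$ put $L^k=\bigotimes_e(L_{e'}\otimes L_{e''})^{k_e}$ and $|k|=\sum k_e$.

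\begin{defin}
\noindent
\begin{enumerate}[(i)]
\item A \emph{monomial} is a pair $(\Gamma,k)$ with all $k_e\geq1$. It stands for $\prod t_e^{k_e}$.
\item A \emph{monomial ideal} is a set $\cI$ of isomorphism classes of monomials which is stable under increasing $k$, and which contains $(\Gamma/e,k)$ if and only if it contains $(\Gamma,k)$ for $k_e\gg0$. We identify it with the subsheaf of $\cO(-\partial)$ that it generates.
\item The ideal $\mathfrak q_{\Gamma,k}$ consists of the $(\Gamma',k')$ which admit no contraction $\Gamma'\to\Gamma$ with $k'\leq k$ on $E(\Gamma)$. An ideal is \emph{$K$-bounded} if it is an intersection of ideals $\mathfrak q_{\Gamma,k}$ with $|k|\leq K$.
\item The \emph{slice} $\cI_{\Gamma,k}$ is the monomial ideal on $Y_\Gamma$ formed by the $k'$ such that $(k,k')\in\cI$.
\end{enumerate}
\end{defin}

An ideal is $K$-bounded exactly when each monomial outside it contracts to a monomial outside it of degree at most $K$. Hence the slices of a $K$-bounded ideal are $K$-bounded.

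\begin{lem}\label{L:cech}
Let $\cI$ be a monomial ideal and let $\cI'=\cI\cap\bigcap_\alpha\mathfrak q_{\Gamma_\alpha,k_\alpha}$, with $|k_\alpha|\leq K$. Then $\cI/\cI'$ has a right resolution $\cR^0\to\cR^1\to\cdots$ with the following property. Each $\cR^u$ has a filtration of length at most $(u+1)K+1$, whose quotients are direct sums of sheaves
$$\xi_{\Gamma*}(L^k\otimes\cI_{\Gamma,k}),\qquad |k|\leq(u+1)K,$$
where $\Gamma$ contracts to some $\Gamma_\alpha$. For $u=0$ the pairs that occur are the $(\Gamma_\alpha,k)$ with $k\leq k_\alpha$. The construction is functorial in $\cI$.
\end{lem}
\begin{proof}
Locally, $\cI'$ is the intersection of $\cI$ with the ideals $\mathfrak b=(t_e^{k_{\alpha,e}+1}:e\in E(\Gamma_\alpha))$, one for each branch of each $\xi_{\Gamma_\alpha}$. Put
$$\cR^u=\bigoplus_{(\mathfrak b_0,\dots,\mathfrak b_u)}\cI/\big(\cI\cap(\mathfrak b_0+\dots+\mathfrak b_u)\big),$$
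with the \v Cech differential. In each multidegree this complex is zero or the cochain complex of a simplex, so it resolves $\cI/\cI'$. The tuples of branches are the branches of the fiber products of the $\xi_{\Gamma_\alpha}$. These fiber products are disjoint unions of stacks $Y_\Gamma$, where $E(\Gamma)$ is the union of $u+1$ edge sets. It remains to filter by the total degree in the variables $t_e$ with $e\in E(\Gamma)$.
\end{proof}

\subsection{Flow ideals}

Let $X=\Mgb$. A \emph{flow} on $X$ is a vector $m\in\bbR^n$ with $\sum m_j=0$. For a set $S$ of markings put $m(S)=\sum_{j\in S}m_j$. We say that $S$ \emph{splits} $m$ if both $S$ and its complement meet the support of $m$. For $m\neq0$, let $\|m\|$ be the minimum of $|m(S)|$ over these sets.

Given a monomial $(\Gamma,k)$ and a set $A$ of vertices, let $m(A)$ be the sum of the $m_j$ over the legs in $A$. Let $\partial A$ be the set of edges joining $A$ to its complement, and put
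$$\cp(A)=\sum_{e\in\partial A}\sqrt{k_e}.$$

\begin{defin}
The \emph{flow ideal} $\cJ(m)$ consists of the monomials such that $\cp(A)>|m(A)|$ for every proper non-empty set $A$ of vertices. In particular $\cJ(0)=\cO(-\partial)$.
\end{defin}

We will work on products $Y=X\times T$, with $T$ as an auxiliary factor. There $\cJ(m)$ means $\cJ(m)\boxtimes\cO_T(-\partial)$, and $m_j=0$ at the markings of $T$. The bundles $\Omega^u$ and $\cE_r$ are those of $X$, and $F$ is the Frobenius of $X$ times the identity of $T$.

\begin{lem}\label{L:flow}
\noindent
\begin{enumerate}[(i)]
\item On $\Mb_{g,n+1}$ we have $\cJ(m,0)=\pi^*\cJ(m)\big(-\sum_j(\lfloor m_j^2\rfloor+1)D_j\big)$.
\item The Cartier operator identifies $\mathcal H^u\big(F_*(\Omega^\bullet\otimes\cJ(\sqrt p\,m))\big)$ with $\Omega^u\otimes\cJ(m)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) When the new point lies at a node, that edge is subdivided and $t_e=t_{e_1}t_{e_2}$. Both sides then impose the old conditions with $k_e=\min(k_{e_1},k_{e_2})$. Along $D_j$ there is one new edge $e$, and the only new condition is $k_e>m_j^2$.

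(ii) In multidegree $k$ the logarithmic de Rham complex is acyclic unless $p$ divides $k$. Moreover $pk$ lies in $\cJ(\sqrt p\,m)$ if and only if $k$ lies in $\cJ(m)$.
\end{proof}

\begin{defin}
Let $b$ be a real vector indexed by the markings of a product $Y$. A vector bundle $\cW$ on $Y$ has \emph{weights $\leq b$} if it has a filtration whose quotients have the form $L^a\otimes\cN^{-1}$ with $a\leq b$.
\end{defin}

There is no restriction on the rank. Since the $L_j$ are nef, we can always take $a=\lfloor b\rfloor$.

\subsection{Poles along the reducible curves}\label{S:poles}

Let $U\subset X$ be the locus of irreducible curves. Locally, for a non-separating set $N$ of edges, let $\cC_N$ be the quotient of $\cO(*\partial)$ by the span of the Laurent monomials with $k_e\geq1$ for some $e\in N$. With the quotient maps and the usual signs, the sums $\bigoplus_{|N|=u}\cC_N$ form a complex $\cC$ of quasi-coherent sheaves on $X$. In multidegree $k$ it is the augmented cochain complex of $\Sigma_\Gamma$, where $\Gamma$ is obtained by contracting the edges with $k_e\geq1$.

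Over $U$ every set of edges is non-separating, so $\cC$ resolves $\cO(-\partial)$ there. Each $\cC_N$ is the direct image of a sheaf on the principal open set $\{t_e\neq0\text{ for }e\notin N\}$, which lies in $U$. Hence $\cC$ is the derived direct image of $\cO_U(-\partial)$.

Let $\cC_c\subset\cC$ be given by the multidegrees with $\sum_e\max(1-k_e,0)\leq c$. Let $m$ be a flow with full support and $\|m\|>0$. Define $\cC_c(m)\subset\cC_c$ by requiring $\cp(A)>|m(A)|$ whenever $m(A)\neq0$, where edges with $k_e\leq0$ have capacity zero. Then $\cC_0(m)=\cJ(m)$, and Fact \ref{F:matroid} gives
\begin{equation}\label{E:gr}
\cC_c(m)/\cC_{c-1}(m)\simeq\bigoplus_{(\Gamma,k)}\Big(\xi_{\Gamma*}\big(L^k\otimes\cJ(m)\big)\otimes V_\Gamma\Big)^{\Aut(\Gamma,k)}[-b_1(\Gamma)].
\end{equation}
Here $k\leq0$ and $\sum(1-k_e)=c$, and $V_\Gamma$ is the cohomology of $\Sigma_\Gamma$. Only graphs with all legs at a single vertex occur, and $\cJ(m)$ refers to that factor of $X_\Gamma$. The group $\Aut(\Gamma,k)$ permutes the branches of $\xi_\Gamma$ freely, so the invariants are derived invariants. On $X\times T$ we tensor all these complexes with $\cO_T(-\partial)$.

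\begin{prop}\label{P:poles}
Fix $g\geq1$, $n\geq2$ and $i<2g-3+n$. There are integers $C,c,c'$ with the following property. Let $m,m'$ be flows on $X$ such that $m(S)m'(S)>0$ and $|m'(S)|\geq|m(S)|+c'$ for all proper non-empty $S$. Let $\cW$ be a bundle on $X\times T$ with weights $\leq m_j^2$ at the markings of $X$. Then the map
$$H^i\big(\cW\otimes\cJ(m')(-C\partial_X)\big)\to H^i\big(\cW\otimes\cC_c(m)\big)$$
is zero.
\end{prop}
\begin{proof}
We work over $\Fpb$. Take $C$ and $\cA$ from Theorem \ref{T:theta}, with $\cA$ pulled back from the coarse space. Apply Fact \ref{F:keel} to $X$ and to the stacks $\Mb_{g-r,n+2r}$. It shows that the contraction of the coarse space defined by $L_1$ contracts no curve meeting $U$, so it is an isomorphism over the image of $U$. Hence, for some $b>0$, finitely many global sections of $\mathcal P=L_1^b\otimes\cA^{-1}$ generate it on $U$.

Their Koszul complex gives a map $\cO\to\cK$ which is a quasi-isomorphism on $U$. Here $\cK$ is a finite complex in degrees $\geq0$, whose terms are sums of positive powers of $\mathcal P$. Thus $\cO(-\partial)\to\cC$ factors through $\cK(-\partial)$ in the derived category. As $\cK$ is perfect, the same is true of $\cO(-\partial)\to\cC_c$ for some $c$.

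Let $m''$ be an integral flow at bounded distance from $(m+m')/2$. If $c'$ is large, then $\cJ(m')\subset\cJ(m'')$ and $\cJ(m'')(\partial)\cdot\cC_c\subset\cC_c(m)$. The second inclusion holds because lowering an exponent by $c$ lowers a capacity by at most $\sqrt c$. So our map factors through
$$H^i(\cW\otimes\cG_{m''}\otimes\cK).$$
If $c'$ is large, then for each of the finitely many powers $\mathcal P^u$ in $\cK$ the graded pieces of $\cW\otimes\mathcal P^u$ have the form $L^{m''^2}\otimes\cA^{-1}\otimes\cN^{-1}$ on $X$. The group therefore vanishes, by Theorem \ref{T:theta} and the K\"unneth formula.
\end{proof}

\section{The vanishing theorem}\label{S:van}

This section proves a statement about flow ideals whose case $m=0$ is the vanishing for $L^a(-\partial)$. To keep track of uniformity we work with sequences, indexed by an integer $\nu$ that we usually omit.

\begin{defin}
An \emph{admissible sequence} consists of products $Y=X\times T$ with $X=\Mgb$, flows $m^0,m^1$ on $X$, and vector bundles $\cW$ on $Y$, such that:
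\begin{enumerate}[(a)]
\item the number of markings of $Y$ is bounded, and the sum of the genera of its factors tends to infinity;
\item $\cW$ has weights $\leq(m^0_j)^2+K$, for an integer $K\geq0$ independent of $\nu$;
\item either $m^0=m^1=0$ for all $\nu$, or else the two flows have the same non-empty support, $\|m^0\|\to\infty$, and there is $\eta>0$ independent of $\nu$ such that
\begin{equation}\label{E:gap}
m^0(S)m^1(S)>0,\qquad|m^1(S)|-|m^0(S)|\geq\eta\sqrt{|m^1(S)|}
\end{equation}
for every $S$ that splits them.
\end{enumerate}
We refer to the two cases in (c) as $m=0$ and $m\neq0$. Put $m^\tau=(1-\tau)m^0+\tau m^1$ and $\cJ^\tau=\cJ(m^\tau)$. These ideals decrease as $\tau$ grows.

A sequence of systems of vector spaces $M^\tau$, with transition maps $M^{\tau'}\to M^\tau$ for $\tau<\tau'$, is \emph{negligible} if for all $0<\tau<\tau'<1$ the transition map is zero for $\nu\gg0$.
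\end{defin}

\begin{teo}\label{T:van}
For every admissible sequence and every $q$, the system $H^q(Y,\cW\otimes\cJ^\tau)$ is negligible.
\end{teo}

Let $\HH_i$ be this statement for $q\leq i$. The statement $\HH_{-1}$ is empty.

\begin{rmk}\label{R:seq}
The following observations will be used without comment.
\begin{enumerate}[(i)]
\item Negligible systems are stable under subquotients and extensions, hence under filtrations of bounded length. A direct sum is negligible if every sequence of summands is.
\item In proving $\HH_i$ we may pass to subsequences. Restricting $\tau$ to a subinterval gives another admissible sequence.
\item Arguing by contradiction, $\HH_i$ gives uniform statements. Once $K$, $\eta$ and the number of markings are fixed, the map from $\tau=1$ to $\tau=0$ is zero as soon as the genus and $\|m^0\|$ are large. For $m=0$ the cohomology itself vanishes as soon as the genus is large.
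\item For $m\neq0$ the gap \eqref{E:gap} tends to infinity. So, for splitting sets $S$, a bounded change of $m^\tau(S)$ is absorbed by an arbitrarily small change of $\tau$.
\end{enumerate}
\end{rmk}

\subsection{Changing the coefficients}

\begin{lem}\label{L:bounded}
Assume $\HH_i$. Take an admissible sequence and $K'$-bounded ideals $\cI$ on $Y$, with $K'$ fixed. Then $\cW\otimes(\cJ^\tau\cap\cI)$ and $\cW\otimes\cJ^\tau/(\cJ^\tau\cap\cI)$ have negligible cohomology in degrees $\leq i$.
\end{lem}
\begin{proof}
We first describe the slices $(\cJ^\tau)_{\Gamma,k}$ for bounded $|k|$ and large $\nu$. If $m=0$, the slice is $\cO(-\partial)$. If $m\neq0$, it is zero unless the support of $m$ lies at one vertex of $\Gamma$. In that case, taking this vertex as the distinguished factor of $Y_\Gamma$, we have
\begin{equation}\label{E:slice}
\cJ^\tau\subset(\cJ^\tau)_{\Gamma,k}\subset\cJ^{\tau-\epsilon}
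\end{equation}
for each $\epsilon>0$ and $\nu\gg0$, because the edges of $\Gamma$ have bounded capacity. Now $(Y_\Gamma,m^0,m^1,\cW\otimes L^k)$ is admissible. So Lemma \ref{L:cech} gives the assertion for the quotient, and the other one follows.
\end{proof}

\begin{lem}\label{L:taut}
Assume $\HH_i$. For every admissible sequence and every fixed strict polynomial functor $\cV$ of basic bundles, $\cW\otimes\cV\otimes\cJ^\tau$ has negligible cohomology in degrees $\leq i$.
\end{lem}
\begin{proof}
By Lemma \ref{L:dev} we may assume that $\cV=\cV'\otimes\cE_r$ is a product of $d$ bundles $\cE_{r_j}$. We argue by induction on $d$. Let $b_j=\lfloor(m_j^0)^2+K\rfloor$. On $\Mb_{g,n+1}\times T$, the bundle
$$\cW'=\pi^*\cW\otimes L_{n+1}^r\Big(\sum b_jD_j\Big)$$
has weights $\leq b_j$ at the old markings and $\leq r$ at the new one. By \eqref{E:jets} and induction, $\cW'\otimes\pi^*\cV'\otimes\cJ^\tau$ has negligible cohomology in degrees $\leq i$. By Lemma \ref{L:flow}(i) this sheaf is
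$$\pi^*(\cW\otimes\cV'\otimes\cJ^\tau)\otimes\omega_{\log}^r\Big(-\sum c_j^\tau D_j\Big),\qquad c^\tau_j=\lfloor(m_j^\tau)^2\rfloor+1-b_j.$$
The cohomology we want is obtained by replacing each $c_j^\tau$ by $0$. This changes the sheaf by sheaves $\cW\otimes\cQ_j^\tau\otimes\cV'\otimes\cJ^\tau$ on $D_j\times T\cong Y$, where $\cQ_j^\tau$ is filtered by powers $L_j^u$ with $u<\max(c_j^\tau,0)$.

If $j$ is outside the support of $m$, then $\cQ_j^\tau$ does not depend on $\tau$, and induction applies. Otherwise $c_j^\tau>0$ for $\nu\gg0$. The transition map from $\tau'$ to $\tau$ then factors through $\cW\otimes\cQ_j^\tau\otimes\cV'\otimes\cJ^{\tau'}$. Since $\cW\otimes\cQ_j^\tau$ has weights $\leq(m^\tau)^2+K$, induction applies on the interval $[\tau,\tau']$.
\end{proof}

\subsection{Frobenius descent}

\begin{lem}\label{L:frob}
Assume $\HH_{i-1}$. For every admissible sequence, the kernel of
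$$F^*:H^i(\cW\otimes\cJ(m^\tau))\to H^i(F^*\cW\otimes\cJ(\sqrt p\,m^\tau))$$
is negligible.
\end{lem}
\begin{proof}
Let $\cB^u\subset\mathcal Z^u$ be the boundaries and cycles of the complex in Lemma \ref{L:flow}(ii). The kernel is a quotient of $H^{i-1}(\cW\otimes\cB^1)$. There are exact sequences
$$0\to\cB^u\to\mathcal Z^u\to\Omega^u\otimes\cJ(m^\tau)\to0,\qquad0\to\mathcal Z^u\to F_*(\Omega^u\otimes\cJ(\sqrt p\,m^\tau))\to\cB^{u+1}\to0.$$
The sequence $(Y,\sqrt p\,m^0,\sqrt p\,m^1,F^*\cW)$ is admissible. By Lemma \ref{L:taut} and induction on $q$, the system $H^q(\cW\otimes\cB^u)$ is negligible for all $u$ and all $q\leq i-1$.
\end{proof}

\begin{prop}\label{P:full}
Assume $\HH_{i-1}$. Take an admissible sequence such that $g\to\infty$, the flows have full support on $X$, and $\cW$ has weights $\leq(m_j^0)^2$ at the markings of $X$. Then $H^i(\cW\otimes\cJ^\tau)$ is negligible.
\end{prop}
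\begin{proof}
Put $M_l^\tau=H^i(F^{l*}\cW\otimes\cJ(p^{l/2}m^\tau))$. It is enough to show that $M_0^1\to M_0^0$ is zero for $\nu\gg0$.

\un{Step I:} For each large $\nu$ there is an $l$ such that the map $M_0^1\to M_l^{1/4}$ is zero.

Consider a summand $(\Gamma,k)$ of \eqref{E:gr} and the groups
\begin{equation}\label{E:polar}
H^q\big(X_\Gamma\times T,\ F^{l*}\cW\otimes L^k\otimes\cJ(p^{l/2}m^\tau)\big),\qquad q+b_1(\Gamma)\leq i-1.
\end{equation}
At the vertices without legs, all weights are $\leq0$. If at least $i$ of these vertices are not tripods, the groups vanish by Lemma \ref{L:H0}(i) and the K\"unneth formula. Otherwise $X_\Gamma$ has a bounded number of markings, by Lemma \ref{L:graph}.

So $\HH_{i-1}$ gives a $\nu_0$ with the following property. For $\nu\geq\nu_0$, for all $l$ and for all $(\Gamma,k)$, the transition map of \eqref{E:polar} is zero on every interval whose end flows satisfy \eqref{E:gap} with $\eta=1$. Call such an interval \emph{long}. By the Hochschild--Serre spectral sequence for $\Aut(\Gamma,k)$, the transition map of
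\begin{equation}\label{E:quot}
H^{i-1}\big(F^{l*}\cW\otimes\cC_c(p^{l/2}m^\tau)/\cJ(p^{l/2}m^\tau)\big)
\end{equation}
is zero on a union of $ci$ consecutive long intervals.

Now fix a large $\nu\geq\nu_0$, take the constants of Proposition \ref{P:poles}, and let $l$ be large. Then $F^{l*}$ sends $\cJ(m^1)$ into $\cJ(p^{l/2}m^{3/4})(-C\partial_X)$. By Proposition \ref{P:poles}, the image of $M_0^1$ in $M_l^{1/2}$ comes from the group \eqref{E:quot} at $\tau=1/2$. For large $l$ the interval $[1/4,1/2]$ is a union of $ci$ long intervals, and Step I follows.

\un{Step II:} Descent from level $l$ to level $0$.

Choose $0=\tau_0<\tau_1<\dots<1/4$ with $\tau_{l+1}-\tau_l=\gamma p^{-l/4}$, for a constant $\gamma>0$. The flows $p^{l/2}m^{\tau_l}$ and $p^{l/2}m^{\tau_{l+1}}$ satisfy \eqref{E:gap} with the constant $\gamma\eta$, whatever $l$ is. Together with $F^{l*}\cW$ they therefore form an admissible sequence, for every choice of integers $l=l_\nu$.

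By Lemma \ref{L:frob}, the following holds for $\nu\gg0$ and for all $l$ simultaneously: a class in $M_l^{\tau_{l+1}}$ which is killed by $F^*$ vanishes in $M_l^{\tau_l}$. We start from Step I and conclude by descending induction on $l$.
\end{proof}

\begin{prop}\label{P:small}
Assume $\HH_{i-1}$. Take an admissible sequence with $g\to\infty$ and with $n\geq2$ constant. Let $\mu$ be a fixed flow with full support. Suppose that $\cW$ has weights $\leq\mu_j^2$ at the markings of $X$ outside the support of $m$. Then the map
$$H^i(\cW\otimes(\cJ^\tau\cap\cJ(\mu)))\to H^i(\cW\otimes\cJ^\tau)$$
has negligible image.
\end{prop}
\begin{proof}
The possible capacities form a closed discrete subset of $\bbR$. Hence $\cJ(\mu)\subset\cJ(\mu')$ for all $\mu'$ in a neighborhood of $\mu$ which does not depend on $g$. In this neighborhood choose $\mu^0$ and $\mu^1=(1+\epsilon)\mu^0$, with $|\mu^0_j|\geq|\mu_j|$ and with $\mu^0(S)\neq0$ for all proper non-empty $S$. Put $\wt m^\tau=m^\tau+\mu^\tau$, and fix $0<\tau_1<\dots<\tau_5<1$. For $\nu\gg0$ we have
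$$\cJ^{\tau_5}\cap\cJ(\mu)\subset\cJ(\wt m^{\tau_4}),\qquad|\wt m^{\tau_3}(S)|\geq|m^{\tau_2}(S)|\ \text{ for all }S.$$

By Lemma \ref{L:frob}, the kernel of $F^{l*}$ on $H^i(\cW\otimes\cJ^\tau)$ is negligible for each fixed $l$. So we can choose $l=l_\nu$ tending to infinity so slowly that the transition map of this kernel from $\tau_2$ to $\tau_1$ is zero for $\nu\gg0$. Since $l\to\infty$, Proposition \ref{P:full} applies to $F^{l*}\cW$ and the flows $p^{l/2}\wt m^{\tau_3}$ and $p^{l/2}\wt m^{\tau_4}$. Thus a class coming from $\cJ^{\tau_5}\cap\cJ(\mu)$ lies in the kernel of $F^{l*}$ at $\tau_2$, and it vanishes at $\tau_1$.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Theorem \ref{T:van}]
We assume $\HH_{i-1}$ and prove $\HH_i$. The argument below is run twice, first for $m=0$ and then for $m\neq0$.

If $m=0$, the K\"unneth formula reduces us to the case where $Y=X$ and $\cW$ is a line bundle. By Lemma \ref{L:H0}(ii) we may assume $i\geq1$. If $m\neq0$, the case $m=0$ is already known in degree $i$. It settles the sequences in which a factor of $T$ has unbounded genus, so we may assume $g\to\infty$. We number the markings so that $x_1$ is in the support of $m$.

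If $n\geq2$, choose a fixed flow $\mu$ with $\mu_j\geq1$ for $j\geq2$, such that $\cW$ has weights $\leq\mu_j^2$ at the markings of $X$ outside the support of $m$. Put $P=-\mu_1$.

If $n=1$, then $m=0$. Choose $P\geq1$ such that $\cW=L^a\otimes\cN^{-1}$ with $1\leq a\leq P^2$. On $\Mb_{g,2}$ we have
$$\pi^*(\cW(-\partial))\subset L_1^a\otimes\pi^*\cN^{-1}(-\partial),$$
and the quotient is filtered by the sheaves $L^u\otimes\cN^{-1}(-\partial)$ on $D_1$, for $1\leq u<a$. By $\HH_{i-1}$, and since $\pi$ has a section, $H^i(\cW(-\partial))$ injects into the cohomology of the larger sheaf. This reduces the case $n=1$ to the case $n=2$ with the same $P$.

So let $n\geq2$. When $m=0$ we also argue by induction on $\lfloor P\rfloor$. Given a monomial, let $V$ be the vertex set of the graph of the factor $X$. For $A\subset V$ put
$$\ex(A)=\cp(A)-\mu(A),\qquad\chi(A)=\sum_{v\in A}(2g_v-2+n_v).$$
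Call $A$ \emph{tight} if $\ex(A)\leq0$. The sets $\emptyset$ and $V$ are tight. Any other tight set does not contain $x_1$, and it satisfies $1\leq\cp(A)\leq P$. So every tight set satisfies
\begin{equation}\label{E:tight}
\sum_{e\in\partial A}k_e\leq P^2,\qquad0\leq-\ex(A)\leq P-1.
\end{equation}

\un{Step I:} Removing the large tight sets.

Let $h\geq1$ be a constant. Call a tight set $A\neq V$ \emph{bad} if $\chi(A)\geq h$ and, in the case $m=0$, also $\chi(V\setminus A)\geq h$. The monomials without bad sets form a $P^2$-bounded ideal $\cI$. We claim that, for $h$ large, $\cW\otimes\cJ^\tau/(\cJ^\tau\cap\cI)$ has negligible cohomology in degrees $\leq i$.

By Lemma \ref{L:cech} and \eqref{E:slice}, it suffices to consider $\cW\otimes L^k\otimes\cJ^\tau$ on $Y_\Gamma$, where $|k|\leq(i+1)P^2$ and $\Gamma$ contracts to a graph with a bad set $A$. The number of edges is bounded independently of $h$. So for large $h$, the preimage of $A$ contains a vertex whose genus is as large as we wish.

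If $m\neq0$, this vertex does not carry the flow. Its factor has no cohomology in degrees $\leq i$, by the case $m=0$. If $m=0$, there is a second vertex of large genus outside $A$. By $\HH_{i-1}$, the two factors have no cohomology in degrees $<i$, so $Y_\Gamma$ has none in degrees $<2i$. Since $i\geq1$, the claim follows. We now fix $h$.

\un{Step II:} A filtration of $\cI$.

A \emph{frame} of a monomial is a pair of tight sets $A\subsetneq B$ with $\chi(A)<h$ and $\chi(V\setminus B)<h$. Its \emph{core} is $B\setminus A$, and its \emph{rank} is the pair
$$\Big(\chi(B\setminus A),\ \sum_{e\in\partial A\cup\partial B}k_e\Big).$$
We order the ranks lexicographically. Their number is bounded, by \eqref{E:tight}. Let $\cI_r\subset\cI$ be the $2P^2$-bounded ideal of the monomials with no frame of rank smaller than $r$. Every monomial has the frame $(\emptyset,V)$. So these ideals, followed by zero, filter $\cI$ in a bounded number of steps.

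We apply Lemma \ref{L:cech} to the quotient of $\cJ^\tau\cap\cI_r$ by the next term. The $(\Gamma_\alpha,k_\alpha)$ are the monomials with a frame of rank $r$ and with edge set $\partial A\cup\partial B$. The terms $\cR^u$ with $u\geq1$ contribute only cohomology of degree $<i$, which is negligible by \eqref{E:slice} and Lemma \ref{L:bounded}. In $\cR^0$ the slices with $k\neq k_\alpha$ are zero, because such a $k$ gives a frame of smaller rank.

It remains to take $(\Gamma,k)=(\Gamma_\alpha,k_\alpha)$ with $\cI'=(\cI_r)_{\Gamma,k}\neq0$, and to show that
\begin{equation}\label{E:last}
H^i\big(Y_\Gamma,\ \cW\otimes L^k\otimes(\cJ^\tau\cap\cI')\big)
\end{equation}
is negligible. By Lemma \ref{L:bounded}, the map from \eqref{E:last} to
\begin{equation}\label{E:target}
H^i\big(Y_\Gamma,\ \cW\otimes L^k\otimes\cJ^\tau\big)
\end{equation}
has negligible kernel. We show that it has negligible image.

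\un{Step III:} A flow on the core.

Attach a number $w_j$ to each marking of the core. Put $w_j=\mu_j$ at a leg, $w_j=\sqrt{k_e}$ at an edge $e$ going to $A$, and $w_j=-\sqrt{k_e}$ at an edge $e$ going to $V\setminus B$. All $|w_j|$ are at least $1$. At the markings of the core outside the support of $m$, the bundle $\cW\otimes L^k$ has weights $\leq w_j^2$. Put $\alpha=-\ex(A)$ and $\beta=-\ex(B)$.

Take a monomial of $\cI'$ and a set $A'$ of its vertices lying over the core. Let $\cp'(A')$ be its capacity on $Y_\Gamma$. Then
$$\ex(A\cup A')=-\alpha+\cp'(A')-w(A').$$
For the whole core this gives $\sum w_j=\beta-\alpha$. If $A'$ is a proper non-empty part of the core, then $A\cup A'$ is not tight. Otherwise, since it is not bad, one of the pairs $(A\cup A',B)$ and $(A,A\cup A')$ would be a frame of smaller rank. Applying this to $A'$ and to its complement in the core, we get
\begin{equation}\label{E:core}
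\cp'(A')>\max\{w(A')+\alpha,\ \beta-w(A')\}\geq0.
\end{equation}
In particular the core is connected. So it is a single vertex $v$ of $\Gamma$, whose genus tends to infinity. There are two cases.

\un{I Case:} $w$ takes both signs. This always happens if $m\neq0$, because then $B=V$ and $v$ carries the support of $m$. Add $\alpha$ to one positive entry of $w$, and subtract $\beta$ from one negative entry. The result is a flow $\mu'$ with $|\mu_j'|\geq|w_j|$, and \eqref{E:core} implies that $\cI'\subset\cJ(\mu')$. Only finitely many $\mu'$ occur. We conclude by Proposition \ref{P:small}, applied with the factor $v$ as $X$.

\un{II Case:} $w$ has constant sign, so that $m=0$. By \eqref{E:tight} we have $\sum|w_j|=|\beta-\alpha|\leq P-1$. If $v$ has one marking, put $P'=|w_1|$. Otherwise number its markings so that $|w_1|$ is minimal, and use the flow with entries $|w_j|$ for $j\geq2$, so that $P'=\sum_{j\geq2}|w_j|$. In both cases $P'\leq P-1$. By the induction on $\lfloor P\rfloor$, the factor $v$ has no cohomology in degrees $\leq i$. Hence \eqref{E:target} is zero.
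\end{proof}

\section{Stability for the cotangent line bundles}\label{S:stab}

In this section we prove Theorem B(1) over $\Fpb$ for $\cV=L^a$, where $a_1=0$ and all $a_j\geq0$. Call a marking \emph{plain} if its exponent is zero. For a finite set $S$ of additional plain markings, put
$$V_g(S)=H^q(\Mb_{g,n\sqcup S},L^a),\qquad d=q+\sum a_j,\qquad h=d+1.$$

Suppose that we glue a fixed connected stable curve along plain markings, and that its remaining markings are plain. By the K\"unneth formula, the induced map on cohomology does not depend on the moduli of that curve. We use this repeatedly.

In particular, $V_g$ is a covariant functor of the pointed set $S\sqcup\{x_1\}$. Indeed, take a pointed map $S\sqcup\{x_1\}\to S'\sqcup\{x_1\}$ and a curve marked by $n\sqcup S'$. We forget the points of $S'$ outside the image. We replace $x_1$ and each remaining point of $S'$ by its preimage, placed on a rational tail if it has several elements. Forgetful maps act through the inclusion $\pi^*L^a\subset L^a$.

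The maps $s^*$ are natural for this structure. Sending single elements of $S$ to the base point gives commuting idempotents, and hence a decomposition
$$V_g(S)=\bigoplus_{S'\subset S}V_g^{\mathrm{cr}}(S'),$$
where $V_g^{\mathrm{cr}}(S')$ is the common kernel of these idempotents on $V_g(S')$.

\begin{lem}\label{L:ran}
\noindent
\begin{enumerate}[(i)]
\item $V_g^{\mathrm{cr}}(S)=0$ if $|S|>d$.
\item The iterate $s^{h*}$ kills $V_{g+h}^{\mathrm{cr}}(S)$ if $S\neq\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The complex $R\pi_*\cO(\sum a_jD_j)$ is an iterated extension of $\cO$, of $R^1\pi_*\cO[-1]$, and of the $L_j^{-u}$ with $1\leq u\leq a_j$. The bundle $R^1\pi_*\cO$ is compatible with forgetful maps. By induction on $d$ it follows that
$$\dim H^q(\Mb_{g,n+t},L^a\otimes\cG)=O(t^d)$$
for every vector bundle $\cG$ pulled back from $\Mgb$. On the other hand, $\dim V_g(\{1,\dots,t\})\geq\binom{t}{|S|}\dim V_g^{\mathrm{cr}}(S)$.

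(ii) For $|S|\leq h$, let $u_S:\Mb_{g,n\sqcup S}\to\Mb_{g+h,n}$ glue a connected curve of genus $h-|S|$ along $x_1$ and $S$. This curve carries one further marking, the new $x_1$. We first show that, for $\alpha\in V_{g+h}(\emptyset)$,
\begin{equation}\label{E:ran}
u_{\{z\}}^*\alpha=\pi^*s^{h*}\alpha.
\end{equation}
The classes $u_S^*\alpha$ are compatible with all pointed surjections, and $u_\emptyset^*=s^{h*}$. So $u_S^*\alpha=\sum_{S'\subset S}\gamma_{S'}$, where $\gamma_{S'}\in V_g^{\mathrm{cr}}(S')$ does not depend on $S$. Suppose that $t\geq1$ is maximal with $\gamma=\gamma_{\{1,\dots,t\}}\neq0$. By (i) we have $t<h$. Consider the surjection $\{1,\dots,t+1\}\to\{1,\dots,t\}$ which merges the last two elements. Exactly two proper subsets map onto the target, so compatibility gives $2\gamma=\gamma$. This contradiction proves \eqref{E:ran}.

Now let $\alpha\in V_{g+h}(\{y\})$. Apply \eqref{E:ran} with $y$ counted among the fixed markings, and then merge $z$ with $y$. The right hand side becomes $s^{h*}\alpha$. The left hand side becomes the pull-back along a map which glues, at two points, a connected curve carrying $y$. We may choose this curve so that $y$ and the new $x_1$ lie on a rational tail. Hence the left hand side is $u_{\{z\}}^*\alpha'$ for some $\alpha'\in V_{g+h}(\emptyset)$. By \eqref{E:ran} again, $s^{h*}\alpha$ is a pull-back along the map which forgets $y$. Applying this to one element of $S$, with the others counted among the fixed markings, gives (ii).
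\end{proof}

\begin{prop}\label{P:stab}
Given $q$, $n$ and $a$, for $g\gg0$ the map $s^*:V_{g+1}(\emptyset)\to V_g(\emptyset)$ is bijective, and $V_g(S)=V_g(\emptyset)$ for all $S$.
\end{prop}
\begin{proof}
We argue by induction on $q$. Let $X=\Mgb$, and let $\xi_r:\Mb_{g-r,n+2r}\to X$ glue $r$ pairs of plain markings.

\un{Step I:} The complex $\mathcal D=[\cO\to\xi_{1*}\cO\to\xi_{2*}\cO\to\cdots]$, whose differentials are the alternating sums of the face maps, satisfies $H^{q'}(X,L^a\otimes\mathcal D)=0$ for $q'\leq q$ and $g\gg0$.

In multidegree $k\geq0$, the complex $\mathcal D$ is the augmented cochain complex of $\Sigma'_\Gamma$, where $\Gamma$ is obtained by contracting the edges with $k_e\geq1$. Filter $\mathcal D$ by the number of edges with $k_e=0$. By Fact \ref{F:matroid}, the graded pieces are sums of complexes
$$\big(\xi_{\Gamma*}\cO(-\partial)\otimes V'_\Gamma\big)^{\Aut\Gamma}[-b_1(\Gamma)],$$
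as in \eqref{E:gr}. So it suffices to show that $L^a(-\partial)$ has no cohomology in degrees $\leq q$ on $X_\Gamma$, when $b_1(\Gamma)\leq q$. If more than $q$ vertices without legs are not tripods, this follows from Lemma \ref{L:H0}(i). Otherwise it follows from Lemma \ref{L:graph} and the case $m=0$ of Theorem \ref{T:van}.

\un{Step II:} For each fixed $r$, the map $\xi_r^*$ is injective on $V_g(\emptyset)$ for $g\gg0$.

Consider the spectral sequence of $L^a\otimes\mathcal D$, with $E_1^{r,q'}=H^{q'}(\Mb_{g-r,n+2r},L^a)$. For $q'<q$, for bounded $r$ and for large $g$, induction identifies this group with $H^{q'}(\Mb_{g-r,n},L^a)$. Under this identification every face map is the bijection $s^*$. So the differentials $d_1$ are alternately bijective and zero, and these rows are exact in the range $r\leq q+1$. Therefore $\ker\xi_1^*=E_2^{0,q}=E_\infty^{0,q}$, which vanishes by Step I. We iterate this, adding two plain markings each time.

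\un{Step III:} Conclusion.

Let $\alpha\in V_g(\emptyset)$ satisfy $s^*\alpha=0$, and put $r=d+h$. A set $S$ of at most $d$ of the $2r$ new markings misses at least $h$ of the pairs. Sending these $h$ pairs to the base point turns $\xi_r^*\alpha$ into $s^{h*}\xi_d^*\alpha$. By Lemma \ref{L:ran}(ii), this class equals its component in $V_{g-r}(\emptyset)$, which is $s^{r*}\alpha=0$. Hence the component of $\xi_r^*\alpha$ in $V^{\mathrm{cr}}_{g-r}(S)$ vanishes. Lemma \ref{L:ran}(i) gives $\xi_r^*\alpha=0$, and Step II gives $\alpha=0$.

Thus $s^*$ is injective for $g\gg0$. The spaces are finite dimensional, so $s^*$ is bijective for $g\gg0$. The same applies to $V_g(S)$ for $|S|\leq d$. Lemma \ref{L:ran} then shows that $V_g^{\mathrm{cr}}(S)=0$ for all $S\neq\emptyset$.
\end{proof}

\section{Proof of the Main Results}\label{S:main}

We first explain the passage from $\Fp$ to $R$. The cohomology of a vector bundle on $\Mgb^{\bbZ_{(p)}}$ is computed, after any base change, by the \v Cech complex of an affine \'etale cover. This is a bounded below complex of flat $\bbZ_{(p)}$-modules with finitely generated cohomology, and so is the fiber of $s^*$. Let $M$ be such a complex, and suppose that $M\otimes\Fp$ is exact in degrees $\leq i$. By the universal coefficient theorem and Nakayama's lemma, $H^q(M)=0$ for $q\leq i$ and $H^{i+1}(M)$ is free. Hence $M\otimes R$ is exact in degrees $\leq i$ for every $R$. So it suffices to prove the assertions on coherent cohomology over $\Fp$, for all $i$.

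\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{T:van} and Lemma \ref{L:taut} to $Y=\Mgb$ with $g\to\infty$, with $m=0$ and with $\cW=L^a$. This gives (1). It also gives the first assertion of (2), because $\Omega^1$ is basic. The second assertion follows from the Hodge to de Rham spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem B]
Part (1): let $h^q(\cV)$ be the cohomology of the fiber of
$$s^*:R\Gamma(\Mb_{g+1,n},\cV)\to R\Gamma(\Mgb,\cV),$$
regarded as a sequence in $g$ modulo finitely many terms. We must show that it vanishes for all $q$. The sequences \eqref{E:twist} and \eqref{E:jets} are compatible with $s$, and so are the residues at $x_2,\dots,x_n$. By Lemma \ref{L:dev}, it suffices to treat $\cV=\cE_{r_1}\otimes\dots\otimes\cE_{r_d}\otimes L^a$. We use induction on $d$. The case $d=0$ is Proposition \ref{P:stab}.

Write $\cV=\cV'\otimes\cE_r\otimes L^a$. Compatibly with $s$, its cohomology is that of
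$$\pi^*\cV'\otimes\pi^*L^a\otimes L_{n+1}^r\quad\text{on }\Mb_{g,n+1}.$$
Replacing $\pi^*L^a$ by $L^a$ changes this sheaf by bundles $\cV'\otimes L^{a'}$ on the sections $D_j$ with $j\neq1$, where $0\leq a'\leq a$. By \eqref{E:jets}, the bundle $\pi^*\cV'$ has a finite resolution whose terms are filtered by products of fewer than $d$ bundles $\cE_{r_j}$ with non-negative powers of $L_{n+1}$. Induction applies to all these bundles.

Part (2): the logarithmic cotangent bundle of $\mathbb P(\cO\oplus L_1)$ is the pull-back of
$$\wt\Omega=\pi_*\omega_{\log}^2(-x_2-\dots-x_n).$$
So the Hodge and de Rham cohomology of $\cM^1_{g,n}$ are computed on $\Mgb$ by the complex $\Lambda^\bullet\wt\Omega$ of $\mathbb G_m$-invariant logarithmic forms.

The restriction of a logarithmic de Rham complex to a boundary divisor is the complex of invariant logarithmic forms on the punctured normal bundle of that divisor. Choose tangent vectors at the two markings of the fixed genus one curve. Then the punctured normal bundle along $s$ becomes the bundle of non-zero tangent vectors at $x_1$. This gives the stabilization map, a morphism of differential graded algebras $s^{-1}\Lambda^\bullet\wt\Omega\to\Lambda^\bullet\wt\Omega$. In degree one it is dual to extending a deformation trivially over the glued curve, so it is the restriction of quadratic differentials.

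The bundle $\wt\Omega$ is the kernel of the residues of $\cE_2$ at $x_2,\dots,x_n$. Hence the proof of (1) applies to $\Lambda^j\wt\Omega$. This gives the assertion for Hodge cohomology, and the Hodge filtration gives it for de Rham cohomology.
\end{proof}

\section{Some consequences}\label{S:cons}

Theorem A can be read as a Lefschetz theorem for the boundary, although $\partial$ is not ample.

\begin{cor}
Fix $p$, $q$ and a tautological bundle $\cV$. For $g\gg0$ and every $\bbZ_{(p)}$-algebra $R$, the restriction map $H^q(\Mgb^R,\cV)\to H^q(\partial^R,\cV)$ is an isomorphism. \qed
\end{cor}

For the structure sheaf we can also remove the markings.

\begin{cor}\label{C:O}
Fix $p$, $q$ and $n$. For $g\gg0$ and every $\bbZ_{(p)}$-algebra $R$, the pull-back map $H^q(\Mb_g^R,\cO)\to H^q(\Mgb^R,\cO)$ is an isomorphism, and these modules do not depend on $g$.
\end{cor}
\begin{proof}
As in Section \ref{S:main}, the first assertion can be checked over $\Fp$. The $r$-th fiber power of the universal curve over $\Mb_g$ has the same $\cO$-cohomology as $\Mb_{g,r}$, since both direct images on $\Mb_g$ equal $(R\pi_*\cO)^{\otimes r}$. By Proposition \ref{P:stab}, for large $g$ the projections between the fiber powers with $r\geq1$ induce isomorphisms in any given range of degrees. Flat descent along the universal curve then gives the first assertion. The second follows from Theorem B(1).
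\end{proof}

\section{Appendix: a uniform vanishing theorem for theta bundles}\label{S:app}

We work over $\Fpb$ and fix $X=\Mgb$, with $g\geq1$ and $n\geq2$. A line bundle on a stack is called ample if a power of it comes from an ample line bundle on the coarse space. In the following result, it matters that $\cA$ and $C$ do not depend on $m$.

\begin{teo}\label{T:theta}
There are an ample line bundle $\cA$ on $X$ and an integer $C$ with the following property. For every flow $m\in\bbZ^n$, the inclusion $\cJ(m)(-C\partial)\to\cJ(m)$ factors in the derived category through a complex $\cG_m$ such that
$$H^q(X,\cG_m\otimes L^{m^2}\otimes\cA^{-1}\otimes\cN^{-1})=0$$
for all $q<2g-3+n$ and all $\cN$. Here $m^2=(m_j^2)_j$.
\end{teo}

We need two facts on compactified Jacobians.

\begin{fact}\label{F:jac}
\noindent
\begin{enumerate}[(i)]
\item \cite{Est,Melo} The torsion-free rank one sheaves of degree $0$ which are $x_1$-quasistable for the trivial polarization form a proper Deligne--Mumford stack $J$. It has a projective coarse space and a universal sheaf $\cF$, and the fibers of $J\to X$ have dimension $g$.
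\item \cite{AP} The section $\cO(\sum m_jx_j)$ over the interior extends to a morphism $\aj:\wt X\to J$, for a proper toroidal modification $\rho:\wt X\to X$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{T:theta}]
After refining $\rho$, we may assume that $\wt X$ is smooth with normal crossing boundary, and that $\cJ(m)\cO_{\wt X}=\cO(-\phi_0)$ is invertible. We may also assume that $-E$ is $\rho$-ample, for an effective boundary divisor $E$. The inequalities defining $\cJ(m)$ cut out a convex set, so this ideal is integrally closed. Toric vanishing then gives $R\rho_*\cO(-\phi_0)=\cJ(m)$.

\un{Step I:} Construction of $\cG_m$.

Let $\lambda$ be the Hodge line bundle, and put
$$\Theta=\big(\det R\pi_*\cF\otimes\det R\pi_*(\cF\otimes\omega_\pi)\big)^{-1}\otimes\lambda^2.$$
For a family of line bundles $\mathcal L$, this is the inverse of the Deligne pairing $\langle\mathcal L,\mathcal L\rangle$. Hence $\aj^*\Theta=\rho^*L^{m^2}(-\phi)$, for a boundary divisor $\phi$.

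We compare $\phi$ and $\phi_0$ along a boundary component of $\wt X$. A transversal trait gives a family of curves whose nodes have thicknesses $\ell_e$, and the component has multiplicity $|\ell|=\sum\ell_e$ in $\rho^*\partial$. For a divisor $d$ of degree zero on the metric dual graph, let $\En(d)$ be the least energy $\sum\ell_ei_e^2$ of a current $i$ with divergence $d$.

On the regular semistable model, correcting a divisor of multidegree $d$ by a vertical $\bbQ$-divisor, so as to reach multidegree zero, raises its self-intersection by $\En(d)$ (compare \cite{Zh}). The divisor $\sum m_jx_j$ and its quasistable twist have the same correction. So $\phi$ has multiplicity $\En(m)-\En(d)$, where $d$ is the quasistable multidegree. The sum of the absolute values of the entries of $d$ is bounded in terms of $(g,n)$. Hence $0\leq\En(d)\leq(C-1)|\ell|$, for an integer $C$ independent of $m$.

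The multiplicity of $\phi_0$ is the minimum of $\sum k_e\ell_e$ over the monomials of $\cJ(m)$. By the max-flow min-cut theorem, each such monomial admits a current with divergence $m$ and $i_e^2\leq k_e$. Conversely, each such current gives a monomial of $\cJ(m)$, namely $k_e=\lfloor i_e^2\rfloor+1$. So this multiplicity lies between $\En(m)$ and $\En(m)+|\ell|$. We obtain
$$\phi\leq\phi_0\leq\phi+C\rho^*\partial,$$
and $\cG_m=R\rho_*\cO(-\phi)\otimes\cO(-C\partial)$ gives the required factorization.

It remains to find an ample $\cA_0$ and an integer $t$, independent of $m$, such that
\begin{equation}\label{E:want}
H^q\big(\wt X,\ \aj^*\Theta\otimes\rho^*(\cA_0^{-t}\otimes\cN^{-1})\big)=0\qquad\text{for }q<2g-3+n.
\end{equation}
We take $\cA_0$ in the tautological Picard group. For $\cA$ we can then take any power of $\cA_0$ such that $\cA\otimes\cA_0^{-t}(C\partial)$ is nef.

\un{Step II:} Asymptotic vanishing, following K\"uronya \cite{Kur}.

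Choose a sufficiently ample $H$ on $J$, with $g$ sections whose common zero locus $W$ is finite over $X$. Let $M$ be a line bundle on $\wt X$, twisted by a rational boundary divisor. Call $M$ \emph{positive} if it is ample on $\aj^{-1}(W)$ and $M\otimes H^u$ is ample on $\wt X$ for $u\gg0$. Positivity is preserved by positive powers and by nef twists.

Let $M$ be a positive line bundle, let $Z'\to\wt X$ be a finite morphism from a projective scheme, and let $\cG$ be a coherent sheaf on $Z'$. Suppose that $\cG$ is supported on the zero locus of the first $g-c$ sections. We claim that
\begin{equation}\label{E:kur}
H^j(Z',\cG\otimes M^N\otimes H^u)=0\qquad\text{for }j>c,\ N\gg0\text{ and all }u\geq0.
\end{equation}
For $c=0$ this is Fujita's vanishing theorem. In general, induction on $c$ applies to the kernel and cokernel of multiplication by the next section. So for $j>c$ the group injects into the one for $u+1$. It vanishes for large $u$, again by Fujita's theorem. This proves \eqref{E:kur}.

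\un{Step III:} Uniform vanishing.

Choose a finite flat surjection $Z\to X$ from a projective scheme \cite[Thm. 2.1]{KV}. Say that a vector bundle $\cV$ on $X$ has \emph{slope $\leq t$} if its pull-back to $Z$ has a right resolution by vector bundles whose terms of degree $\leq\dim X$ are sums of powers $\cA_0^u$ with $u\leq t$. Every bundle has slope $\leq t$ for some $t$. These bounds add under tensor products, and Frobenius pull-back multiplies them by $p$. Let $\sigma\geq0$ bound the slopes of all the $\Omega^u$. We claim that
\begin{equation}\label{E:unif}
H^q(\wt X,\rho^*\cV\otimes\lfloor M^{-1}\rfloor)=0\qquad\text{if }q<2g-3+n,\ M\text{ is positive, and }\cV\text{ has slope }\leq-q\sigma.
\end{equation}

The logarithmic cotangent bundle of $\wt X$ is $\rho^*\Omega^1$. As in Lemma \ref{L:flow}(ii) (see also \cite{Hara}), the complex $F_*(\rho^*\Omega^\bullet\otimes\lfloor M^{-p}\rfloor)$ has cohomology sheaves $\rho^*\Omega^u\otimes\lfloor M^{-1}\rfloor$. By induction on $q$ and the exact sequences in the proof of Lemma \ref{L:frob}, the group in \eqref{E:unif} injects into
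$$H^q(\wt X,\rho^*F^{l*}\cV\otimes\lfloor M^{-p^l}\rfloor)$$
for every $l$. We compute this group with the \v Cech nerve of $Z\times_X\wt X\to\wt X$, whose terms $Z'$ are projective Cohen--Macaulay schemes of dimension $3g-3+n$. Using the resolution of $\cV$, we are reduced to finitely many groups
$$H^{q'}\big(Z',\lfloor(M\otimes\cA_0^{-u})^{-p^l}\rfloor\big),\qquad q'\leq q,\quad u\leq0.$$
They vanish for $l\gg0$, by Serre duality and the case $c=g$ of \eqref{E:kur}. This proves \eqref{E:unif}.

Finally, choose $t_1$ such that $\Theta^{-1}\otimes\cA_0^{t_1}$ is ample on $W$. For small rational $\epsilon>0$,
$$M=\aj^*\Theta^{-1}\otimes\rho^*(\cA_0^{t_1}\otimes\cN)(-\epsilon E)$$
is positive, and $\lfloor\epsilon E\rfloor=0$. So \eqref{E:unif}, with $\cV$ a power of $\cA_0$, gives \eqref{E:want} for $t=t_1+\sigma\dim X$.
\end{proof}

\end{document}
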